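\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\1}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Which sparse random graphs are spatial?\\ Structure and rigidity of local limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

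\begin{document}
\maketitle

\begin{abstract}
Give $n$ vertices i.i.d.\ hidden labels in an arbitrary space, and join each pair independently with a probability that depends on the two labels. The space and the connection rule may change with $n$, and no geometry is assumed.

When the degrees are uniformly integrable, we show that every local limit is a branching process of Poisson random graphs, glued at cut vertices. Under a regularity condition on vertex types, which holds for instance when all vertices are statistically alike, all cycles lie in spatial inhomogeneous random graphs (SIRGs) on unimodular locally compact groups. This condition and a condition on codegrees are together necessary and sufficient for the limit itself to be a countable mixture of such SIRGs. The clustering coefficient bounds the dimension of the groups that carry most triangles.

We also prove that Euclidean SIRGs are rigid. Any model in our class whose neighbourhoods of radius two have the limiting law of a hyperbolic or geometric inhomogeneous random graph can be turned into the corresponding SIRG by changing $o(n)$ edges. For connection functions that increase with the weights, the local limit determines both the dimension and the connection function.
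\end{abstract}

\section{Introduction and main results}

Many network models place the vertices in a hidden space and let nearby vertices connect more easily. Examples are hyperbolic random graphs \cite{KPKVB}, geometric inhomogeneous random graphs \cite{BKL} and continuum scale-free percolation \cite{DW}. Van der Hofstad, van der Hoorn and Maitra \cite{HHM} gathered these models in the class of \emph{spatial inhomogeneous random graphs} (SIRGs), and identified their local limits as weighted random connection models on $\R^d$. Their theorem leads from a geometry to local statistics, such as degrees and clustering.

In applications the inference runs the other way. The space is not observed, and it is postulated because of the local statistics. Krioukov \cite{Kri} argued from a maximum-entropy principle that strong clustering implies geometry. It need not always do so \cite{ABS}; for example, one can create clustering by gluing small communities together in a tree-like way \cite{BJR11,Kur}. This leaves three questions. Are there mechanisms other than trees, communities and geometry? Can local statistics certify that a network is spatial? Do they determine its dimension and connection function?

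Work on the last two questions usually starts from a given geometric family. Clustering and short cycles have been used to estimate the dimension in specific models \cite{Alm,FGKS}. A manifold can be recovered from a random geometric graph with growing degrees \cite{HJM}, or from graph distances in its giant component \cite{DGM}.

We address the three questions for all sparse random graphs with i.i.d.\ hidden labels and conditionally independent edges. We describe the structure of their local limits, and characterize the spatial limits by two conditions that mention no geometry. We then show that, for the standard scale-free spatial models, neighbourhoods of radius two determine the entire graph up to $o(n)$ edges, as well as all its parameters.

\paragraph{Organization of the paper.}
This section introduces the model and states the theorems. Section~\ref{sec:disc} contains examples, a consequence for clustering, and a comparison with earlier work. Section~\ref{sec:proofs} contains the proofs.

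\subsection{Rooted graphs and local convergence}

Let $\mathcal G_\star$ be the Polish space of connected, locally finite rooted graphs, up to isomorphism. We write $B_r$ for the rooted subgraph induced by the vertices within graph distance $r$ of the root. Random graphs $G_n$ converge \emph{locally weakly} to a random element of $\mathcal G_\star$ if, for each $r$, the ball $B_r$ around a uniform vertex converges in distribution \cite{BS}. They converge \emph{locally in probability} if the empirical distributions of these balls converge in probability. The \emph{edit distance} between two graphs on $n$ vertices is the least number of edge insertions and deletions that makes them isomorphic.

\subsection{Model description and assumptions}

A \emph{latent space} $M=(S,\mu,p)$ consists of a standard Borel space $S$, a $\sigma$-finite measure $\mu$, and a symmetric measurable function $p\colon S^2\to[0,1]$. Its degree and codegree functions are
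\[
D(x)=\int p(x,y)\,\mu(dy),\qquad c(x,y)=\int p(x,z)p(y,z)\,\mu(dz),
\]
and we require $D<\infty$ almost everywhere. The \emph{Poisson graph} of $M$ at intensity $\lambda$ has as vertices the points of a Poisson process with intensity measure $\lambda\mu$. Vertices at $x$ and $y$ are joined independently with probability $p(x,y)$. The intensity is $1$ unless stated otherwise.

A \emph{rooted} latent space also has a distinguished point $o$ with $D(o)<\infty$, possibly of measure zero. In its Poisson graph we add a root vertex at $o$ and keep only the component of the root. It is a \emph{star} if $D=0$ almost everywhere, so that every edge contains the root.

\begin{definition}[Latent-variable random graphs]
Let $M_n=(S_n,\mu_n,p_n)$ be latent spaces with $\mu_n(S_n)=n$, and let $\xi_1,\dots,\xi_n$ be i.i.d.\ with law $\mu_n/n$. The graph $G_n$ on $[n]$ contains each edge $\{i,j\}$ with probability $p_n(\xi_i,\xi_j)$, independently given the labels.
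\end{definition}

No relation between the spaces $M_n$ is required. Our standing assumption is the following.

\begin{assumption}[Sparsity]\label{ass:sparse}
The expected degrees $D_n(\xi_1)$, $n\ge1$, are uniformly integrable.
\end{assumption}

Two further assumptions are used only in Theorem~\ref{thm:geometry} and its corollary. The \emph{type} $\tau_n(x)$ of a label $x$ is the law on $\mathcal G_\star$ of the Poisson graph of $M_n$ rooted at $x$. Let $(\xi,\xi')$ be the labels at the ends of a typical edge, so that their law is proportional to $p_n(x,y)\mu_n(dx)\mu_n(dy)$. Let $\xi''$ be a conditionally independent copy of $\xi'$ given $\xi$. If $G_n$ has a local limit that is not almost surely a single vertex, then $(\tau_n(\xi),\tau_n(\xi'))$ converges in distribution, by Lemma~\ref{lem:limit}.

\begin{assumption}[Regular types]\label{ass:types}
The limiting law of $(\tau_n(\xi),\tau_n(\xi'))$ is absolutely continuous with respect to the product of its marginals.
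\end{assumption}

\begin{assumption}[Non-vanishing codegrees]\label{ass:codeg}
We have $\lim_{\varepsilon\downarrow0}\limsup_{n}\pr\big(c_n(\xi',\xi'')\le\varepsilon\big)=0$.
\end{assumption}

Assumption~\ref{ass:types} says that neighbouring types mix according to a kernel, as weights do in an inhomogeneous random graph. It is automatic when the limiting type takes only countably many values. It excludes a continuously distributed environment that can be read off from the types of both ends of an edge. Assumption~\ref{ass:codeg} says that two neighbours of a vertex have a non-vanishing chance of sharing a second neighbour.

We next define the two kinds of limits.

\begin{definition}[Branching Poisson graphs]
Let $\cT$ be a standard Borel space. For $t\in\cT$, let $M_t$ be a rooted latent space and $\phi_t$ a map from it to $\cT$, both depending universally measurably on $t$. Start from one vertex, with a possibly random type in $\cT$. Each vertex of type $t$ is the root of its own independent Poisson graph of $M_t$. The other vertices of that graph are its children, and a child located at $x$ has type $\phi_t(x)$. The union of all these graphs is a \emph{branching Poisson graph}.
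\end{definition}

\begin{definition}[SIRGs on groups]
Let $\sG$ be a unimodular, locally compact, second countable group with a Haar measure $dg$, and let $(\Omega,P)$ be a $\sigma$-finite standard space of \emph{weights}. A \emph{SIRG on $\sG$} is a latent space $(\sG\times\Omega,\,dg\otimes P,\,p)$ with
\[
p\big((g,w),(h,w')\big)=\kappa(g^{-1}h,w,w'),\qquad \iiint\kappa(g,w,w')\,dg\,P(dw)P(dw')<\infty .
\]
If $P$ is a probability measure, the \emph{rooted SIRG} is its Poisson graph rooted at the identity, with a root weight drawn from $P$.
\end{definition}

A SIRG is \emph{Euclidean} if $\sG=\R^d$ with Lebesgue measure, $P$ is a probability measure, and $\kappa$ depends on $g$ only through $\|g\|$. We then write $\GG_\infty(d,\kappa)$ for the rooted SIRG. These are the limits found in \cite{HHM}. We write $\GG_n(d,\kappa)$ for the latent-variable graph obtained by restricting the locations to a cube of volume $n$. It satisfies Assumption~\ref{ass:sparse}. It converges locally to $\GG_\infty(d,\kappa)$, because the cubes, seen from a uniform point, exhaust $\R^d$.

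\subsection{Statement of main results}

Our first theorem needs only sparsity.

\begin{theorem}[Structure of local limits]\label{thm:structure}
Under Assumption~\ref{ass:sparse}, every subsequence of $(G_n)$ has a further subsequence that converges locally in probability. Every such limit is a branching Poisson graph.
\end{theorem}

The spaces $M_n$ need not have any symmetries. The next theorem shows that symmetries nevertheless appear in the limit.

\begin{theorem}[Emergence of geometry]\label{thm:geometry}
Let Assumption~\ref{ass:sparse} hold, and let $G_n$ converge locally to a limit that is not almost surely a single vertex.
\begin{enumerate}
\item[(a)] Under Assumption~\ref{ass:types}, there are at most countably many SIRGs $(\sG_i,\Omega_i,P_i,\kappa_i)$ such that the limit is a branching Poisson graph of the following form. Almost surely, each space $M_t$ that is used consists of a star and at most countably many copies of these SIRGs. The parent occupies one point of each copy, there are no other connections between the parts, and the type of a child in a copy is a function of $i$ and of its weight. The expected number of copies of the $i$th SIRG in which the root of the limit has weight in $dw$ is $P_i(dw)$.
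\item[(b)] The limit is a countable mixture of rooted SIRGs on groups if and only if Assumptions~\ref{ass:types} and~\ref{ass:codeg} both hold.
\end{enumerate}
\end{theorem}

A SIRG on a compact group has finitely many edges, and is simply a finite community. So part (a) says that, for regular types, the limit is built from tree edges, finite communities and spatial graphs on non-compact groups, and from nothing else.

The remaining theorems concern Euclidean SIRGs. We say that a SIRG has \emph{positive codegrees} if $c>0$ almost everywhere.

\begin{theorem}[Radius two determines the graph]\label{thm:recognition}
Let $\GG_\infty(d,\kappa)$ have positive codegrees. Let $(G_n)$ be any sequence of latent-variable graphs satisfying Assumption~\ref{ass:sparse}. Suppose that the ball $B_2$ around a uniform vertex of $G_n$ converges in distribution to the ball $B_2$ of $\GG_\infty(d,\kappa)$. Then $G_n$ converges locally in probability to $\GG_\infty(d,\kappa)$, and the edit distance between $G_n$ and $\GG_n(d,\kappa)$ is $o(n)$ in probability, under any coupling.
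\end{theorem}

For real weights, a quantile transformation lets us assume that the weights are uniform on $(0,1)$. The weight distribution is then part of $\kappa$.

\begin{theorem}[The local limit determines the geometry]\label{thm:identify}
Let $\GG_\infty(d,\kappa)$ and $\GG_\infty(d',\kappa')$ have uniform weights on $(0,1)$ and positive mean degree, and let $\kappa,\kappa'$ be non-decreasing in the weights. If the two rooted graphs have the same law, then $d=d'$ and $\kappa=\kappa'$ almost everywhere. If one of them has positive codegrees, it is enough that their balls $B_2$ have the same law.
\end{theorem}

Theorems~\ref{thm:recognition} and~\ref{thm:identify} assume no continuity or monotonicity in the distance, and no moment condition beyond a finite mean degree.

\section{Consequences and discussion}\label{sec:disc}

\subsection{Examples}

\paragraph{Scale-free spatial models.}
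The limiting connection functions listed in \cite[Section 2.1]{HHM} for geometric inhomogeneous random graphs, hyperbolic random graphs and continuum scale-free percolation are non-decreasing in the weights. They also have positive codegrees. Either $\kappa$ is everywhere positive, or it is a threshold function and any two points are both adjacent to every nearby point of large enough weight. Theorems~\ref{thm:recognition} and~\ref{thm:identify} therefore apply whenever the mean degree is finite, including the case of infinite variance.

\paragraph{The Gilbert graph.}
For $\kappa=\1_{\{\|x\|\le1\}}$, Theorem~\ref{thm:identify} applies, but no fixed radius $r$ determines the limit. A disjoint union of tori of side $2r+3$ has the same law of $B_r$ and contains no long induced paths. So the codegree hypothesis in Theorem~\ref{thm:recognition} cannot be omitted.

\paragraph{Samples from arbitrary graphs.}
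Let $S_n$ be the vertex set of a finite graph, let $\mu_n$ be uniform, and let $p_n$ be the adjacency matrix. Then $G_n$ is obtained by sampling $n$ vertices with replacement, and Theorem~\ref{thm:structure} applies whenever the sample is sparse. If the graphs are vertex-transitive, there is only one type, and Theorem~\ref{thm:geometry}(a) applies too. The same holds for geometric graphs on any sequence of compact homogeneous spaces, such as spheres of growing dimension.

\paragraph{Several geometries at once.}
Give each vertex two independent locations, and join two vertices if they are close in either location, as in \cite{LT}. In the limit, each vertex lies in two spatial graphs, and these are glued in a tree-like way. Here Assumption~\ref{ass:types} holds and Assumption~\ref{ass:codeg} fails.

\subsection{Consequences for clustering and dimension}

The identity component of a locally compact group is homeomorphic to the product of a compact group and some $\R^d$ \cite{Iwa,Tao}. We call this $d$ the \emph{non-compact dimension} of the group. Let $\deg$ be the degree of the root of the local limit, and let $T$ be the number of ordered pairs of adjacent neighbours of the root. In Theorem~\ref{thm:geometry}(a), each triangle lies in one copy of a SIRG. Let $T_{\ge d}$ be the part of $T$ that comes from groups of non-compact dimension at least $d$.

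\begin{corollary}[Clustering forces low dimension]\label{cor:dim}
In the setting of Theorem~\ref{thm:geometry}(a),
\[
\e[T_{\ge d}]\le(3/4)^{d/3}\,\e[\deg(\deg-1)] .
\]
In particular, if $\e[\deg^2]<\infty$ and $\mathrm{CC}=\e[T]/\e[\deg(\deg-1)]>0$, then at least half of $\e[T]$ comes from groups of non-compact dimension less than $11\log(2/\mathrm{CC})$.
\end{corollary}

The exponential order is correct, since $\kappa=e^{-\|x\|^2}$ on $\R^d$ has $\mathrm{CC}=3^{-d/2}$.

\begin{remark}[Manifolds]
By the Gleason--Yamabe theorem \cite{Tao}, every neighbourhood of the identity of $\sG$ contains a compact subgroup $K$ that is normal in an open subgroup, with a Lie group as quotient. Then $\sG/K$ is a homogeneous Riemannian manifold, possibly disconnected or discrete. Averaging $\kappa$ over a small $K$ on both sides changes it arbitrarily little in $L^1$. Thus, up to an arbitrarily small density of edges, each SIRG in Theorem~\ref{thm:geometry} lives on such a manifold.
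\end{remark}

\subsection{Relation to earlier work and open questions}

The Poisson graph of a fixed $\sigma$-finite space is the graphon process of \cite{BCCH}. Frenkel \cite{Fre} introduced a notion of convergence for graphs of intermediate density, which corresponds to bounded $D_n$ in our sampling example, and constructed limit objects for sequences with few short cycles. Branching limits were known for particular models \cite{BJR07,BJR11,Kur}. Our splitting of the latent space in Section~\ref{sec:split} is a concentration--compactness argument, similar in spirit to the sparse decomposition of \cite{HKP}.

The closest predecessor of Theorem~\ref{thm:geometry} is due to Hrushovski \cite{Hru}. He obtains Riemannian homogeneous models for approximately homogeneous relations whose two-step neighbourhoods are commensurable with their one-step neighbourhoods. We assume no such doubling condition, which is why tree-like gluing appears, and we allow a continuum of types with unbounded degrees. Lemmas~\ref{lem:reconstruct} and~\ref{lem:group} adapt known ideas: the reconstruction of a space from a sample \cite{Ver,BCL,Hru}, and the compactness of the automorphism group of a graphon \cite{LS15}. The link between mass transport and unimodularity is from \cite{BLPS}. The step from local convergence to edit distance in Theorem~\ref{thm:recognition} uses \cite{Sch,NS,Ele}. The new point there is that radius two suffices.

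We do not decide which SIRGs on groups are limits of finite models, a version of the approximation problem of \cite{AL}. We also obtain no rates in Theorems~\ref{thm:recognition} and~\ref{thm:identify}, whose proofs use analytic continuation.

\section{Proofs}\label{sec:proofs}

\subsection{Notation and proof strategy}\label{sec:notation}

We first show that the local limit at intensity $1$ determines the local limits at all intensities. Superposing them gives a graph with infinite degrees, in which latent quantities can be read off by laws of large numbers. We then prove that each $2$-connected component of this graph is a sample from one $\sigma$-finite space. The groups in Theorem~\ref{thm:geometry} are the automorphism groups of these spaces. We use the multivariate Mecke formula \cite[Theorem 4.4]{LP} throughout.

\paragraph{Layered graphs.}
A \emph{layered graph} is a connected graph $\Gamma$ with a root $o$, in which every other vertex belongs to one of the layers $1,2,\dots$, and every vertex has finitely many neighbours in each layer. For $N\subset\N$, let $\Gamma[N,v]$ be the component of $v$ in the subgraph induced by $v$ and the layers in $N$. We root it at $v$ and renumber its layers in order. Put $\Gamma^k=\Gamma[[k],o]$. Layered graphs form a Polish space under local convergence of all the $\Gamma^k$, with their layers.

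The \emph{layered sample} of a latent space uses one independent Poisson process for each layer. Then $\Gamma^k$ is the Poisson graph at intensity $k$, with i.i.d.\ uniform layers in $[k]$.

\paragraph{Profiles.}
Fix a partition of $\N$ into infinite sets $N_1,N_2,\dots$. The \emph{profile} of a vertex $v$ is the weak limit, when it exists, of
\[
\frac1J\sum_{j=1}^J\delta_{\Gamma[N_j,v]},\qquad J\to\infty .
\]
The same definition applies to graphs whose vertices carry marks in a Polish space. It also applies to an ordered pair of vertices, if we keep both and ignore any edge between them. In a layered sample, the profile of a vertex at $x$ is almost surely the law of the layered sample rooted at $x$. We call a quantity \emph{robust} if it does not depend on the layers of any finite set of vertices. Profiles are robust.

\paragraph{Connected spaces.}
A latent space of positive measure is \emph{connected} if $D>0$ a.e.\ and it cannot be split into two sets of positive measure with $p=0$ a.e.\ between them. Up to null sets, every latent space is the disjoint union of $\{D=0\}$ and countably many connected \emph{pieces}, with no edges between the parts \cite[Lemma 5.17]{BJR07}.

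Put $R(x,dy)=p(x,y)\mu(dy)/D(x)$ and $\bar R=\sum_{j\ge1}2^{-j}R^j$. In a connected space,
\begin{equation}\label{eq:irreducible}
\bar R(x,\cdot)\text{ and }\mu\text{ have the same null sets whenever }0<D(x)<\infty .
\end{equation}
Indeed, $p$ vanishes a.e.\ between the set where $\bar R(x,\cdot)$ has positive density and its complement. Consequently, any two vertices of the layered sample are joined by a path through a given layer with positive probability, and hence by infinitely many internally disjoint paths. This includes a root with $D(o)>0$.

\subsection{Raising the intensity}

\begin{lemma}[Change of intensity]\label{lem:intensity}
Consider a sequence of rooted latent spaces, possibly random, and write $\pr_{n,\lambda}$ for the law of the $n$th Poisson graph at intensity $\lambda$.
\begin{enumerate}
\item[(a)] Fix $r$. If $B_r$ converges in distribution under $\pr_{n,1}$, then $\pr_{n,\lambda}(B_r\cong H)$ converges for every $\lambda>0$ and every $H$. The limits depend only on the limiting law of $B_r$ at intensity $1$.
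\item[(b)] If $(\pr_{n,1})$ is tight on $\mathcal G_\star$, then so is $(\pr_{n,\lambda})$ for each $\lambda$. Moreover, the maximum of $D$ over $B_r$ is tight under $\pr_{n,\lambda}$, for each $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x_v$ for the location of $v$, and put
\[
V_j=\int\Big(1-\prod_{v\in B_j}\big(1-p(x_v,y)\big)\Big)\mu(dy),\qquad V_{-1}=0 .
\]
(a) An induced copy of $H$ at the root equals $B_r$ exactly when no other vertex is adjacent to its ball of radius $r-1$. By the Mecke formula,
\[
f_n(\lambda):=\pr_{n,\lambda}(B_r\cong H)=\lambda^{|H|-1}\int e^{-\lambda V_{r-1}}\,dm_{n,H},
\]
for a positive measure $m_{n,H}$ that does not depend on $\lambda$. Hence $f_n$ is holomorphic on $\{\operatorname{Re}\lambda>0\}$. Since $f_n\le1$ on the positive axis, $|f_n(\lambda)|\le(|\lambda|/\operatorname{Re}\lambda)^{|H|-1}$.

For $\lambda\le1$, we obtain $B_r$ by thinning the ball at intensity $1$ and taking the $r$-ball of what remains. So $f_n$ converges on $(0,1]$, to a limit determined by the limiting law at intensity $1$. Vitali's theorem and the identity theorem give the claim.

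(b) Given $B_j$ and its locations, the number of vertices at distance $j+1$ is Poisson with mean $\lambda(V_j-V_{j-1})$. Tightness at intensity $1$ therefore makes each $V_r$ tight, and $\max_{B_r}D\le V_r$. For $\lambda>1$, thinning to intensity $1$ retains a given path of length at most $r$ with probability at least $\lambda^{-r}$. Thus
\[
\pr_{n,\lambda}\big(\max\nolimits_{B_r}D>L\big)\le\lambda^r\,\pr_{n,1}\big(\max\nolimits_{B_r}D>L\big).
\]
Finally, $V_j\le|B_j|\max_{B_j}D$, so each $|B_j|$ is tight under $\pr_{n,\lambda}$, by induction.
\end{proof}

Let $\cT$ be the weak closure of the set of laws of Poisson graphs of deterministic rooted latent spaces. By Lemma~\ref{lem:intensity}, if such laws converge to $\tau\in\cT$, the layered samples converge to a law $\hat\tau$ that depends only on $\tau$. A diagonal argument shows that $\tau\mapsto\hat\tau$ is continuous, and it is clearly injective.

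Under $\hat\tau$ the graphs $\Gamma[N_j,o]$ are i.i.d.\ with law $\hat\tau$, since this property passes to limits. So the profile of the root is almost surely $\hat\tau$. We write $\tau(v)=\tau$ when the profile of $v$ is $\hat\tau$.

\begin{lemma}[The layered limit]\label{lem:limit}
Under Assumption~\ref{ass:sparse}, every subsequence has a further subsequence along which the following hold.
\begin{enumerate}
\item[(a)] The law of $\tau_n(\xi_1)$ converges to a law $\Pi$ on $\cT$. The layered sample of $M_n$ rooted at $\xi_1$ converges to a graph $\Gamma$ with law $\int\hat\tau\,\Pi(d\tau)$, and $G_n$ converges locally in probability to $\Gamma^1$.
\item[(b)] Let $\cM=\e\sum_v\delta_{(\Gamma,o,v)}$, where $v$ runs over the neighbours of $o$ in layer $1$ and the layer of $v$ is forgotten. Then $\cM$ is finite and invariant under exchanging $o$ and $v$. A robust property that holds a.s.\ at the root holds a.s.\ at every vertex.
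\item[(c)] If $\cM\ne0$, then $(\tau_n(\xi),\tau_n(\xi'))$ converges in distribution to $(\tau(o),\tau(v))$ under the normalized measure $\cM$.
\end{enumerate}
If $G_n$ converges locally weakly, no subsequence is needed.
\end{lemma}

\begin{proof}
(a) At intensity $1$, count paths of length $j\ge1$ from the root whose last vertex has $D>L$ and whose other vertices have $D\le L'$. Integrating out the locations, starting with the root, bounds their expected number by
\[
(L')^{j-1}\,\e\big[D_n(\xi_1)\1_{\{D_n(\xi_1)>L\}}\big].
\]
By induction on $j$, $\max_{B_j}D$ is tight, and hence so is $|B_j|$. The mean measures of $\tau_n(\xi_1)$ are therefore tight, and so are the laws of $\tau_n(\xi_1)$. This gives $\Pi$, and continuity of $\tau\mapsto\hat\tau$ gives $\Gamma$.

The binomial and Poisson vertex sets can be coupled to differ in $O_{\pr}(\sqrt n)$ vertices, and to lie inside the one at intensity $2$ with high probability. By tightness and exchangeability, none of these vertices is within a fixed distance of the root, with high probability. So $G_n$ converges locally weakly to $\Gamma^1$.

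Let $G_n^{(L)}$ be $G_n$ with all edges at vertices of degree greater than $L$ deleted. Changing one edge of $G_n$ changes at most $C(L,r)$ of the $r$-balls of $G_n^{(L)}$. Apply the Efron--Stein inequality, resampling one label together with the edge variables to earlier vertices. The number of $r$-balls of $G_n^{(L)}$ isomorphic to $H$ then has variance at most $Cn\,\e[\deg(1)^2]$. This is $o(n^2)$, because $D_n\le n$ is uniformly integrable. By tightness, the truncation affects an arbitrarily small expected proportion of the $r$-balls when $L$ is large. So the convergence holds in probability.

(b) In $M_n$, the Mecke formula describes the analogue of $\cM$ by adding two adjacent vertices to the layered sample, with intensity $p_n(x,y)\mu_n(dx)\mu_n(dy)/n$. This is symmetric, and it converges to $\cM$ by uniform integrability. The same holds with any other layer in place of layer $1$. So a robust almost sure property of the root holds at all its neighbours. Induction on the distance extends it to all vertices.

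(c) The pairs are tight, by (a) and uniform integrability. Fix a bounded continuous function $f$, and let $u$ be either end of the edge. In $M_n$, the average of $f(\Gamma[N_j,u])$ over $j\le J$ approximates the integral of $f$ against the profile of $u$, with $L^2$-error $O(J^{-1/2})$ uniformly in $n$. These averages are continuous functions of the doubly rooted graph. Let $n\to\infty$ and then $J\to\infty$.

For the last assertion, the law of $\Gamma^1$ determines that of $\Gamma$ by Lemma~\ref{lem:intensity}(a), and $\Pi$ is the law of $\tau(o)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}\label{sec:split}

The main step is to separate the first generation from the rest.

\begin{proposition}[One generation]\label{prop:one}
For every $\tau\in\cT$ there are a rooted latent space $M_\tau$ and a measurable map $\phi_\tau$ from it to $\cT$ with the following property. Take the layered sample of $M_\tau$. At each non-root vertex, located at $x$ say, attach by its root an independent layered graph with law $\widehat{\phi_\tau(x)}$. The resulting graph has law $\hat\tau$.
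\end{proposition}

\begin{proof}
Choose rooted latent spaces $(S,\mu,p,o)$ whose layered samples $\Gamma_n$ converge in law to $\hat\tau$. We suppress the dependence of the spaces on $n$, and pass to subsequences freely. By Lemma~\ref{lem:intensity}(b), $D(o)$ is bounded. All integers $l,m,L$ below exceed this bound.

Let $N$ count the paths of length at most $j$ from the root in $\Gamma_n^k$ on which all vertices but the last have $D\le L$. The union of two such paths has a spanning tree whose non-leaves have $D\le L$. So $\e[N^2]$ is bounded uniformly in $n$, and for every event $E$,
\begin{equation}\label{eq:CS}
\e[N\1_E]\le C(j,k,L)\,\pr(E)^{1/2}.
\end{equation}

\paragraph{The part of the space on which paths concentrate.}
Let $S^m=\{D\le m\}$, and define
\[
g^m_1=p(o,\cdot)\1_{S^m},\qquad g^m_{j+1}(z)=\1_{S^m}(z)\int g^m_j(y)p(y,z)\,\mu(dy),\qquad h_m=\sum_{j=1}^m g^m_j .
\]
The functions $h_m$ increase with $m$, and
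\begin{equation}\label{eq:h}
\int h_m\,d\mu\le C_m:=\sum_{j\le m}m^j,\qquad \int h_m(y)p(y,z)\,\mu(dy)\le h_{m+1}(z)\quad(z\in S^m).
\end{equation}
The sets $A^m=\{h_m>1/m\}\subset S^m$ increase, and $\mu(A^m)\le mC_m$. We may assume that $\lim_n\int_{A^m}h_l\,d\mu$ exists for all $l,m$. This limit increases with $m$ and is at most $C_l$. If $m_n\to\infty$ slowly enough, the set $A=A^{m_n}$ therefore satisfies
\begin{equation}\label{eq:E1}
\lim_{m\to\infty}\limsup_{n\to\infty}\int_{A\setminus A^m}h_l\,d\mu=0\qquad\text{for all }l .
\end{equation}
For fixed $m$ and large $n$, we have $h_m\le1/m_n$ outside $A$. Hence
\begin{equation}\label{eq:E2}
\lim_{n\to\infty}\int_{A^c}h_lh_m\,d\mu=0\qquad\text{for all }l,m .
\end{equation}
These two facts imply that paths which leave $A$ do not come back:
\begin{equation}\label{eq:E3}
\lim_{n\to\infty}\int_{A^c}\int_{A\cap S^l}h_l(z)p(z,y)\,\mu(dy)\mu(dz)=0 .
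\end{equation}
To see this, fix $m\ge l$. By \eqref{eq:h}, the part with $y\in A\setminus A^m$ is at most $\int_{A\setminus A^m}h_{l+1}\,d\mu$. On $A^m$ we have $1\le mh_m$, so the remaining part is at most $m\int_{A^c}h_lh_{m+1}\,d\mu$. Now apply \eqref{eq:E2} and \eqref{eq:E1}.

\paragraph{The split graph.}
We build a layered graph $\tilde\Gamma_n$. Its \emph{first generation} is the layered sample of a rooted space with measure
\[
\tilde\mu=\1_A\,\mu+p(o,\cdot)\1_{A^c}\,\mu .
\]
The root and the vertices in $A$ are joined among themselves according to $p$. Each first-generation vertex in $A^c$ is joined to the root and to nothing else. To each first-generation vertex, located at $y$ say, we attach an independent layered sample of $(S,\1_{A^c}\mu,p)$ rooted at $y$. Call its law $\widehat{\phi_n(y)}$, where $\phi_n(y)\in\cT$. Every vertex of $\tilde\Gamma_n$ has a location in $S$, and $D$ still denotes the original degree function.

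\paragraph{The split graph also converges to $\hat\tau$.}
Fix $k$ and a finite connected rooted graph $F$. An \emph{embedding} of $F$ is an injective homomorphism that preserves the root. The locations of the embeddings of $F$ in $\Gamma_n^k$ have intensity
\begin{equation}\label{eq:emb}
k^{|F|-1}\prod_{\{u,v\}\in E(F)}p(x_u,x_v)\prod_{v\ne\text{root}}\mu(dx_v).
\end{equation}
Given the locations, let $U$ consist of the root and the vertices located in $A$. Call the locations \emph{admissible} if every component of $F-U$ satisfies one of two conditions: it has exactly one neighbour in $U$, which is not the root; or it is joined to $U$ by a single edge, which ends at the root. By the Mecke formula, the intensity of embeddings in $\tilde\Gamma_n^k$ is \eqref{eq:emb} restricted to admissible locations.

We claim that the inadmissible locations in $S^L$ have total mass $o(1)$ under \eqref{eq:emb}. Take $l\ge\max(L,|F|)$, and let $K$ be a component of $F-U$ that violates admissibility.

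Suppose first that $K$ has two neighbours in $U$. A shortest path from the root to $K$ contains only one of the neighbours of $K$. Continue it through $K$ to another one. This gives a self-avoiding path from the root whose last step goes from $A^c$ to $A$. Extend it to a spanning tree of $F$, bound the other factors by $1$, and integrate out the vertices off the path. The mass is at most a constant times the integral in \eqref{eq:E3}.

Otherwise, $K$ is joined to the root by at least two edges. Then a vertex located in $A^c$ is joined to the root by two internally disjoint paths. In the same way, the mass is at most a constant times $\int_{A^c}h_l^2\,d\mu$. This proves the claim.

Now delete all vertices with $D>L$ from both graphs. The expected numbers of embeddings of any $F$ then differ by $o(1)$, and both are at most $(kL)^{|F|-1}$. These numbers determine the law of $B_r$, as follows. For an induced embedding of a possible $r$-ball $H$, let $Z$ be the number of other vertices adjacent to its $(r-1)$-ball. Then
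\[
|\mathrm{Aut}(H)|\,\pr(B_r\cong H)=\sum_{s\ge0}(-1)^s\,\e\sum_{\text{induced embeddings}}\binom Zs .
\]
The $s$th term is a fixed linear combination of expected embedding counts, and is at most $(kL)^{|H|-1}(kL|H|)^s/s!$ in absolute value. So $\pr(B_r\cong H)$ differs by $o(1)$ between the two truncated graphs.

It remains to remove the truncation. For $\Gamma_n^k$, this is Lemma~\ref{lem:intensity}(b). For $\tilde\Gamma^k_n$, consider paths of length $j$ from the root whose last vertex has $D>L$ and whose other vertices have $D\le L'$. Their expected number is at most the one in $\Gamma_n^k$. By \eqref{eq:CS} and Lemma~\ref{lem:intensity}(b), this tends to $0$ as $L\to\infty$, uniformly in $n$. By induction, $\max_{B_j}D$ is tight in $\tilde\Gamma_n^k$ too. In both graphs the layers are i.i.d.\ uniform, so $\tilde\Gamma_n$ converges in law to $\hat\tau$.

\paragraph{The limit of the first generation.}
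Let $E^m=(A\cap A^m)\cup A^c$, so that $\sup_n\tilde\mu(E^m)<\infty$. Let $\tilde\Gamma_{n,m}$ be the split graph with its first generation restricted to $E^m$. By \eqref{eq:E1} and the tightness of $\max_{B_r}D$,
\begin{equation}\label{eq:trunc}
\lim_{m\to\infty}\limsup_{n\to\infty}\pr\big(B_r(\tilde\Gamma_{n,m}^k)\ne B_r(\tilde\Gamma_n^k)\big)=0 .
\end{equation}
On $E^m$ we have $\tilde\mu\le(mh_m+p(o,\cdot))\mu$. The Mecke formula and \eqref{eq:CS} therefore give
\[
\int_{E^m}\phi_n(y)\big(|B_r|>b\big)\,\tilde\mu(dy)\le C(m)\,\pr\big(|B_{r+m}(\Gamma_n^1)|>b\big)^{1/2}.
\]
Hence the images of $\tilde\mu|_{E^m}$ under $\phi_n$ are tight on $\cT$.

Let $m(y)$ be the least $m$ with $y\in E^m$. Choose $\beta_m>0$ with $\sum_m\beta_m\sup_n\tilde\mu(E^m)\le1$. Make $\beta_{m(y)}\tilde\mu(dy)$ a probability measure by adding an isolated dummy point. Under this measure the marks
\[
\big(m(y),\ \text{probability that $y$ is joined to the root},\ \phi_n(y)\big)
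\]
are tight. The marked first-generation graph on an infinite i.i.d.\ sequence of points thus converges in law along a subsequence. The limit is exchangeable, and its restrictions to disjoint vertex sets are independent. By the Aldous--Hoover theorem \cite[Chapter 7]{Kal}, it is generated from i.i.d.\ uniform points of $[0,1]$ by a connection function and a mark function.

Discard the dummy part, and give the rest of $[0,1]$ the measure $\beta_{m(y)}^{-1}dy$. Add a root with the connection probabilities recorded in the marks. This defines $M_\tau$ and $\phi_\tau$. The degree function is finite a.e., because its bound on each $E^m$ passes to the limit.

Let $\Gamma_*$ be the graph described in the proposition, and let $\Gamma_{*,m}$ be its restriction to first-generation points with $m(y)\le m$. For fixed $m$ and $k$, the first generation is a thinning of a Poisson number of i.i.d.\ points. By continuity of $t\mapsto\hat t$, it follows that $\tilde\Gamma_{n,m}$ converges in law to $\Gamma_{*,m}$. By \eqref{eq:trunc}, the law of $\Gamma_{*,m}$ tends to $\hat\tau$ as $m\to\infty$. The balls $B_r(\Gamma_{*,m}^k)$ increase to $B_r(\Gamma_*^k)$ and are tight, so they are eventually constant. Thus $\Gamma_*$ has law $\hat\tau$.
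\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The data $(M_\tau,\phi_\tau)$ are measurable functions on $[0,1]$ and $[0,1]^2$, and the law they generate is a Borel function of them. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec}, they can be chosen universally measurably in $\tau$.

Apply Proposition~\ref{prop:one} repeatedly to the attached graphs. A vertex of generation $j$ is at distance at least $j$ from the root, so $B_r$ depends only on the first $r$ generations. Hence $\hat\tau$ is the law of the layered branching Poisson graph started from $\tau$. Lemma~\ref{lem:limit}(a) completes the proof, with an initial type drawn from $\Pi$.
\end{proof}

\subsection{The symmetry group of a connected latent space}

Let $(S,\mu,p)$ be connected, with a measurable mark function $\phi$ into a Polish space $\mathcal P$. The rows $a_x=p(x,\cdot)$ are non-zero elements of $L^2(\mu)$ for a.e.\ $x$. Push $\mu$ forward under $x\mapsto(a_x,\phi(x))$, and let $\cX$ be the support of the image in $(L^2(\mu)\setminus\{0\})\times\mathcal P$. We call $\cX$ the \emph{canonical form}. Its metric $\rho$ is the sum of the $L^2$-distance and a complete metric on $\mathcal P$. We keep the notation $\mu$, $a_x$ and $\phi(x)$ on $\cX$.

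The measure on $\cX$ is locally finite. Indeed, given $x\in\cX$, choose a set $E\subset S$ of finite measure, on which $D$ is bounded, with $\langle a_x,\1_E\rangle>0$. The function $y\mapsto\langle a_y,\1_E\rangle$ is continuous, non-negative and positive at $x$, and its integral $\int_ED\,d\mu$ is finite.

The value $p(x,y)$ depends on $x$ only through its row and, by symmetry, on $y$ only through its row, almost everywhere. So $p$ descends to $\cX$, and $\cX$ has the same marked samples as $S$. Each $a_x$, $x\in\cX$, is a limit of rows, and can be viewed as a function on $\cX$. When it is integrable, we use it to connect a root placed at $x$, and write $\sigma(x)$ for the law of the marked layered sample rooted there. We define $\sigma(x,y)$ similarly, with two roots and no edge between them.

An \emph{isomorphism} of canonical forms is a bijection that preserves the inner products $\langle a_x,a_y\rangle$, the marks, the measure $\mu$, and the measure $p\,\mu\otimes\mu$. It carries rows to rows, first almost everywhere and then everywhere by continuity. So it preserves $\sigma$. Let $\sG$ be the automorphism group of $\cX$, with the topology of pointwise convergence.

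\begin{lemma}[Reconstruction]\label{lem:reconstruct}
If the marked layered samples of $\cX$ and $\cX'$ can be coupled to agree with positive probability, then $\cX$ and $\cX'$ are isomorphic. Two points of $\cX$, or two ordered pairs of points, have the same $\sigma$ if and only if they lie in the same $\sG$-orbit.
\end{lemma}

\begin{proof}
Take an outcome on which the samples agree and all the almost sure statements below hold. A vertex $v$ has locations $x_v,x'_v$ and rows $a_v,a'_v$. The law of large numbers over the layers, applied to degrees and common neighbours, gives
\[
D(x_v)=D'(x'_v),\qquad\langle a_u,a_v\rangle=\langle a'_u,a'_v\rangle\quad(u\ne v).
\]
To treat $u=v$, choose distinct vertices $v_1,\dots,v_m\ne u$ with $\|a_{v_i}-a_u\|<\varepsilon$ and $D(x_{v_i})\le D(x_u)+1$. Such vertices exist almost surely. Let $b$ and $b'$ be the averages of their rows in the two spaces. Then
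\[
\langle a'_u,b'\rangle=\langle a_u,b\rangle,\qquad\|b'\|^2\le\|b\|^2+(D(x_u)+1)/m .
\]
Let $m\to\infty$ and $\varepsilon\to0$. The Cauchy--Schwarz inequality gives $\|a'_u\|\ge\|a_u\|$, and equality follows by symmetry.

The samples are dense. So $x_v\mapsto x'_v$ extends to a bijection $\Phi\colon\cX\to\cX'$ that preserves inner products and marks. Summing over vertices in the first $k$ layers,
\[
k^{-1}\sum_v\delta_{x_v}\to\mu,\qquad k^{-2}\sum_{u\sim v}\delta_{(x_u,x_v)}\to p\,\mu\otimes\mu .
\]
Almost surely, these limits hold weakly on each set of a countable base of open sets of finite measure, and on products of such sets. The same is true in $\cX'$. Hence $\Phi$ preserves both measures.

If $\sigma(x)=\sigma(x')$, couple the rooted samples to agree, and construct $\Phi$ from the non-root vertices. Counting common neighbours of the root and $v$ gives $\langle a_x,a_v\rangle=\langle a_{x'},a'_v\rangle$ for every $v$. The marks of the roots agree too. By density, $\Phi x=x'$. Pairs are treated in the same way, and the converse was noted above.
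\end{proof}

\begin{lemma}[The symmetry group]\label{lem:group}
The group $\sG$ is locally compact and second countable, and its point stabilizers are compact. There are a Borel set $\Omega\subset\cX$ meeting each orbit once, and a $\sigma$-finite measure $P$ on $\Omega$, such that $\mu$ is the image of $dg\otimes P$ under $(g,w)\mapsto gw$. Here $dg$ is a left Haar measure.
\end{lemma}

\begin{proof}
As a group of isometries of a separable space, $\sG$ is separable and metrizable. Write $\mathsf B$ for closed balls in $\cX$. Fix $x$, and choose $\delta>0$ with $\mu(\mathsf B(x,2\delta))<\infty$. We show that the symmetric neighbourhood $U=\{g:\rho(gx,x)\le\delta\}$ of the identity is compact.

Suppose that $Uy$ is not totally bounded for some $y$. Then there are $\varepsilon>0$ and $g_1,g_2,\ldots\in U$ for which the balls $g_i\mathsf B(y,\varepsilon)$ are disjoint. By invariance and \eqref{eq:irreducible},
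\[
\int_{\mathsf B(x,2\delta)}\bar R\big(z,g_i\mathsf B(y,\varepsilon)\big)\,\mu(dz)\ge\int_{\mathsf B(x,\delta)}\bar R\big(z,\mathsf B(y,\varepsilon)\big)\,\mu(dz)>0 .
\]
The left sides sum to at most $\mu(\mathsf B(x,2\delta))$, a contradiction.

So any sequence in $U$ has a subsequence along which $g_ny$ and $g_n^{-1}y$ are Cauchy for all $y$. The limits lie in $\cX$, since the norms of rows are preserved. The limiting map is a bijective isometry. It preserves both measures, by dominated convergence for continuous functions supported in small balls. Thus $U$ is compact.

Since $x$ was arbitrary, stabilizers are compact and orbits are closed. Saturations of open sets are open, so a Borel transversal $\Omega$ exists \cite[Theorem 12.16]{Kec}. Each fibre of $(g,w)\mapsto gw$ is a coset of a compact stabilizer. Lift $\mu$ to $\sG\times\Omega$ by using normalized Haar measure on these fibres. The lift is $\sigma$-finite and left-invariant, and is therefore of the form $dg\otimes P$.
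\end{proof}

Pulled back to $\sG\times\Omega$, the connection function has the form $\kappa(g^{-1}h,w,w')$, and the mark depends only on $w$. To obtain a SIRG, we still need $\sG$ to be unimodular and $\kappa$ to be integrable. This is where Assumption~\ref{ass:types} enters.

\subsection{Proof of Theorem~\ref{thm:geometry}}

Let $\Gamma$, $\Pi$ and $\cM$ be as in Lemma~\ref{lem:limit}. Until the last step, we suppose that Assumption~\ref{ass:types} holds.

\paragraph{Blocks and their profiles.}
A \emph{block} is a maximal $2$-connected subgraph with at least three vertices. Under $\hat\tau$, Proposition~\ref{prop:one} and \eqref{eq:irreducible} show that the blocks containing the root are exactly the samples of those pieces of $M_\tau$ that are joined to the root, each taken together with the root.

Mark each vertex $v$ of a block $B$ by its profile in the graph obtained by deleting the edges of $B$. For a block at the root, a non-root vertex at $x$ gets the mark $\widehat{\phi_\tau(x)}$, which we identify with $\phi_\tau(x)$. The mark of the root is determined by $\tau$ and the piece, by the law of large numbers. Let $\sigma(B,v)$ be the profile of $v$ in the marked graph $B$. These quantities are robust, so they exist at all vertices.

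Under $\hat\tau$, the profile $\sigma(B,o)$ is the law of the rooted marked sample of the corresponding piece. Therefore the profiles $\sigma(B,o)$, $B\ni o$, form a deterministic countable set $\Sigma(\tau)$. By Lemma~\ref{lem:limit}(b), almost surely
\begin{equation}\label{eq:list}
\sigma(B,v)\in\Sigma(\tau(v))\qquad\text{for all blocks $B$ and all }v\in B .
\end{equation}

Restrict $\cM$ to edges $\{o,v\}$ that lie in a block $B$. The pair $(\sigma(B,o),\sigma(B,v))$ then has a finite symmetric distribution, which we write as $\pi(d\sigma)Q(\sigma,d\sigma')$. The marginal is
\begin{equation}\label{eq:pi}
\pi(d\sigma)=D(\sigma)\,\vartheta(d\sigma),\qquad\vartheta=\e\sum_{B\ni o}\delta_{\sigma(B,o)},
\end{equation}
where $D(\sigma)>0$ is the mean number of layer-$1$ neighbours of the root under $\sigma$. The measure $D(\sigma)Q(\sigma,\cdot)$ is the intensity, under $\sigma$, of the profiles of these neighbours. In particular, for a point $x$ of a canonical form,
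\begin{equation}\label{eq:Q}
Q(\sigma(x),\cdot)\text{ is the image of }R(x,\cdot)\text{ under }y\mapsto\sigma(y).
\end{equation}
The profile of a non-root vertex is $\sigma(x)$, where $x$ is its location in the canonical form of its piece. By symmetry, $\pi$-a.e.\ $\sigma$ is of this form.

\paragraph{Only countably many spaces occur.}
We claim that $Q(\sigma,\cdot)\ll\pi$ for $\pi$-a.e.\ $\sigma$. For $\Pi$-a.e.\ $\tau$, property \eqref{eq:list} holds $\hat\tau$-a.s., and, by Assumption~\ref{ass:types}, the intensity under $\hat\tau$ of the types of the root's layer-$1$ neighbours is absolutely continuous with respect to $\Pi$. Fix such a $\tau$, and let $\pi(Z)=0$. By \eqref{eq:pi}, the set
\[
Z^*=\{t\in\cT:\Sigma(t)\cap Z\ne\emptyset\}
\]
is $\Pi$-null. So, $\hat\tau$-a.s., no layer-$1$ neighbour of the root has its type in $Z^*$. By \eqref{eq:list}, $Q(\sigma,Z)=0$ for every $\sigma\in\Sigma(\tau)$. This proves the claim.

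Thus $Q(\sigma,d\sigma')=q(\sigma,\sigma')\pi(d\sigma')$ with $q$ symmetric. Decompose the space of profiles into countably many pieces $F_i$ that are connected for $q\wedge1$. For each $i$, choose a $\pi$-typical $\sigma_i\in F_i$, and write $\sigma_i=\sigma(x_i)$ with $x_i$ in a canonical form $\cX_i$.

The measure $\sum_j2^{-j}Q^j(\sigma_i,\cdot)$ has the same null sets as $\pi|_{F_i}$, by the argument for \eqref{eq:irreducible}. By \eqref{eq:Q}, it is also the image of $\bar R(x_i,\cdot)$ under $\sigma$. Applying \eqref{eq:irreducible} in $\cX_i$, we conclude that
\begin{equation}\label{eq:equiv}
\pi|_{F_i}\text{ and the image under $\sigma$ of the measure of $\cX_i$ have the same null sets.}
\end{equation}

\paragraph{Unimodularity and integrability.}
Fix $i$ and drop it from the notation. Take $\sG,\Omega,P$ from Lemma~\ref{lem:group}. By Lemma~\ref{lem:reconstruct}, $\sigma$ is injective on $\Omega$. By \eqref{eq:equiv}, it identifies $\vartheta|_F$ with a measure $f(w)P(dw)$, where $0<f<\infty$ a.e.

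Let $\Delta$ be the modular function, so that $\int\psi(g^{-1})\,dg=\int\psi(g)\Delta(g)^{-1}dg$. To a pair $x=gw$, $y=hw'$ associate the triple $(w,w',\Delta(g^{-1}h))$. It is well defined, because $\Delta=1$ on compact subgroups, and it is $\sG$-invariant. By Lemma~\ref{lem:reconstruct}, it is a measurable function of $\sigma(x,y)$. So for an edge in a block, it is a function of the profile of the pair of endpoints. Reversing the edge turns $(w,w',s)$ into $(w',w,1/s)$.

Under $\cM$, restricted to $\sigma(B,o)\in F$, the triple is distributed as $(w,w',\Delta(g))$ under
\[
f(w)\,\kappa(g,w,w')\,dg\,P(dw)P(dw').
\]
Since $\kappa(g,w,w')=\kappa(g^{-1},w',w)$, the reversed triple is distributed as $(w,w',\Delta(g))$ under
\[
f(w')\,\Delta(g)^{-1}\kappa(g,w,w')\,dg\,P(dw)P(dw').
\]
The two distributions agree, by Lemma~\ref{lem:limit}(b), and the ratio of the two densities is a function of the triple. So this ratio equals $1$ a.e.\ on $\{\kappa>0\}$.

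This says that the function $gw\mapsto f(w)/\Delta(g)$ on $\cX$ takes the same value at both ends of almost every edge. Since $\cX$ is connected, the function is a.e.\ constant. Hence $\Delta\equiv1$ and $f$ is constant. Rescaling $P$ and the Haar measure, we may take $f=1$. Then
\begin{equation}\label{eq:finite}
\vartheta|_F=P,\qquad\iiint\kappa(g,w,w')\,dg\,P(dw)P(dw')=\pi(F)<\infty .
\end{equation}
So each $\cX_i$ has the same marked samples as a SIRG on a unimodular group, with marks that are functions of the weights.

\paragraph{Proof of part (a).}
Almost surely, each $\sigma(B,o)$ equals $\sigma(w)$ for some $i$ and some $w\in\Omega_i$. By Lemma~\ref{lem:limit}(b), this holds for every $\sigma(B,v)$. Realize $\Gamma$ as the branching graph of Section~\ref{sec:split}. If a vertex $v$ uses $M_t$, then each piece of $M_t$ joined to its root produces a block $B$. Apart from the mark of the root, $\sigma(B,v)$ is the law of the rooted sample of that piece, marked by $\phi_t$. We may therefore replace the piece by the $i$th SIRG rooted at weight $w$, without changing any law. The part $\{D=0\}$ of $M_t$ is a star, and pieces not joined to the root can be discarded. The last assertion of (a) is \eqref{eq:finite}.

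\paragraph{Proof of part (b): sufficiency.}
Consider the layered sample of $M_n$ rooted at $\xi_1$. The probability that two neighbours of the root in the first $k$ layers have no common neighbour in layers $k+1,\dots,k+J$ is at most
\[
\pr\big(D_n(\xi_1)>L\big)+k^2L\,\e[D_n(\xi_1)]\,\e\big[e^{-Jc_n(\xi',\xi'')}\big].
\]
Let $n$, $J$ and $L$ tend to infinity, in that order. By Assumption~\ref{ass:codeg}, any two neighbours of the root of $\Gamma$ have a second common neighbour. This property is robust, so $\Gamma$ has no cut vertex. A root that is not isolated has infinitely many neighbours. Thus $\Gamma$ is a single vertex or a single block.

By \eqref{eq:finite}, $\sum_iP_i(\Omega_i)\le1$, and $\Gamma$ is the $i$th SIRG with root weight in $dw$ with probability $P_i(dw)$. Normalize each $P_i$ and rescale the Haar measures to compensate. A single vertex is a rooted SIRG with $\kappa=0$. So the limit is a countable mixture of rooted SIRGs.

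\paragraph{Proof of part (b): necessity.}
Suppose the limit is such a mixture. By Lemma~\ref{lem:intensity}(a), $\Gamma$ is the corresponding mixture of layered samples. By group invariance, the type of a vertex is a function of $i$ and its weight. Under $\cM$, the pair $((i,w),(i,w'))$ has a density with respect to a product measure. Hence so does the pair of types, and Assumption~\ref{ass:types} follows from Lemma~\ref{lem:limit}(c).

Suppose Assumption~\ref{ass:codeg} fails. Along a subsequence, $\pr(c_n(\xi',\xi'')\le\varepsilon_n)$ is then bounded below for some $\varepsilon_n\to0$. Both $D_n(\xi)$ and its reciprocal are tight, since the degrees are uniformly integrable with mean bounded below. So, with probability bounded below, the root has neighbours in layers $1$ and $2$ whose codegree is at most $\varepsilon_n$. For fixed $J$, they have a common neighbour in layers $3,\dots,J$ with probability $o(1)$. Letting $n$ and then $J$ tend to infinity, we find that with positive probability two neighbours of the root of $\Gamma$ have no common neighbour beyond layer $2$.

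However, in any latent space,
\[
\iiint p(x,y)p(x,z)\1_{\{c(y,z)=0\}}\,\mu(dx)\mu(dy)\mu(dz)=0 .
\]
By group invariance, two neighbours of the root of a rooted SIRG therefore have positive codegree almost surely, and hence common neighbours in infinitely many layers. This contradiction completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:recognition}}

Let $\Gamma_*$ be the layered sample of $\GG_\infty(d,\kappa)$. Since codegrees are positive, any two of its vertices have a common neighbour. In particular, $B_2(\Gamma_*)=\Gamma_*$.

Let $\Gamma$ be a subsequential layered limit of $(G_n)$. Apply Lemma~\ref{lem:intensity}(a) with $r=2$, both to $(M_n)$ and to the constant sequence given by the SIRG. It shows that $B_2(\Gamma^k)$ and $B_2(\Gamma_*^k)$ have the same law for every $k$. Taking the union over $k$, we see that $B_2(\Gamma)$ has the law of $\Gamma_*$.

Consequently, almost surely, any two vertices within distance $2$ of the root of $\Gamma$ are within distance $2$ of each other. This property is robust, so it holds at every vertex. Suppose that $u$ is at distance $3$ from $o$, and let $v$ be the neighbour of $o$ on a shortest path to $u$. Both $o$ and $u$ are within distance $2$ of $v$, and hence of each other. This is a contradiction.

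Thus $\Gamma=B_2(\Gamma)$ has the law of $\Gamma_*$, and $\Gamma^1$ has the law of $\GG_\infty(d,\kappa)$. By Lemma~\ref{lem:limit}(a), $G_n$ converges locally in probability to $\GG_\infty(d,\kappa)$.

For the edit distance, recall that a unimodular random graph of bounded degree is \emph{hyperfinite} if one can delete a unimodular set of edges of arbitrarily small density so that all components become finite. We use the following consequence of \cite{Sch} and \cite[Theorem 3.1]{NS}; see also \cite[Theorems 1 and 5]{Ele}.
\begin{quote}
If two sequences of $n$-vertex graphs with uniformly bounded degrees converge locally to the same hyperfinite limit, then their edit distance is $o(n)$.
\end{quote}
Fix $L$, and delete all edges at vertices of degree greater than $L$, in both $G_n$ and $\GG_n(d,\kappa)$. Both truncated sequences converge locally in probability to the same truncation of $\GG_\infty(d,\kappa)$. This limit is hyperfinite: delete the edges that cross a uniformly shifted grid of large cubes.

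Applying the quoted result along almost surely convergent subsequences, we find that the truncated graphs have edit distance $o(n)$ in probability. By uniform integrability, the expected number of edges lost in the truncation is at most $\varepsilon(L)n$, where $\varepsilon(L)\to0$ as $L\to\infty$. \qed

\subsection{Proof of Theorem~\ref{thm:identify}}

The last assertion follows from the first, by applying Theorem~\ref{thm:recognition} to the finite version of the other model. So suppose that the two rooted graphs have the same law.

\paragraph{The canonical forms are isomorphic.}
The part $\{D>0\}$ of $\R^d\times(0,1)$ is connected. Indeed, by monotonicity there is a $w_0<1$ such that $f(x)=\kappa(\|x\|,w_0,w_0)$ is not a.e.\ zero. The convolution $f*f$ is positive near the origin, so $\R^d\times(w_0,1)$ is connected. Again by monotonicity, every point with $D>0$ is joined to this set.

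By Lemma~\ref{lem:intensity}(a), the two rooted layered samples have the same law. When the root is not isolated, they consist of the root and the entire sample of $\{D>0\}$. Lemma~\ref{lem:reconstruct}, without marks, gives an isomorphism $\Phi\colon\cX\to\cX'$.

\paragraph{Description of the canonical form.}
Let $b_w$ be the row of the point $(0,w)$, and put $s(w)=\|b_w\|$. The functions $b_w$ are radial in space and increase with $w$. Their closure in $L^2$ is totally ordered, so each element of it is determined by its norm.

Suppose that the rows of $(x_n,w_n)$ converge to a non-zero limit. Along a subsequence on which $w_n$ is monotone, $b_{w_n}$ converges in $L^2$. The $x_n$ are then bounded, since otherwise a further subsequence of the rows would converge weakly to zero. So the limit is a translate of $\lim b_{w_n}$.

It follows that $\cX=\R^d\times I$ for some $I\subset(0,\infty)$, where the second coordinate is the norm. The measure is $dx\otimes\nu$, where $\nu$ is the law of $s(w)$ restricted to $(0,\infty)$. The inner product of $(x,s)$ and $(y,u)$ has the form $c_{s,u}(\|x-y\|)$. This function is continuous, positive at $0$, and tends to $0$ at infinity. Moreover, $c_{s,s}(t)<c_{s,s}(0)$ for $t>0$, because a non-zero $L^2$-function is not periodic. So $\rho$ induces the usual topology on each level $\R^d\times\{s\}$.

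Since $\Phi$ preserves norms, $\Phi(x,s)=(\varphi_s(x),s)$ for homeomorphisms $\varphi_s\colon\R^d\to\R^{d'}$. By invariance of domain, $d=d'$.

\paragraph{Each $\varphi_s$ is a similarity.}
We have
\begin{equation}\label{eq:cc}
c_{s,u}(\|x-y\|)=c'_{s,u}(\|\varphi_s(x)-\varphi_u(y)\|).
\end{equation}
The function $c_{s,s}$ takes uncountably many values, while only countably many level sets of $c'_{s,s}$ contain an interval. So for uncountably many $t>0$, the set on which $c'_{s,s}$ equals $c_{s,s}(t)$ is totally disconnected. For these $t$, the distance $\|\varphi_s(x)-\varphi_s(y)\|$ is constant on each connected component of $\{(x,y):\|x-y\|=t\}$.

If $d\ge2$, this set of pairs is connected. A multiple of $\varphi_s$ then preserves the distance $t$. By the Beckman--Quarles theorem \cite{BQ}, a map from $\R^d$ to itself, $d\ge2$, that preserves one positive distance is an isometry.

If $d=1$, the numbers $t$ for which $\varphi_s(x+t)-\varphi_s(x)$ does not depend on $x$ form an uncountable closed subgroup of $\R$. So they fill $\R$, and $\varphi_s$ is affine.

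\paragraph{Conclusion.}
By \eqref{eq:cc}, the function $y\mapsto c_{s,u}(\|x-y\|)$ is invariant under the point reflections in $x$ and in $\varphi_u^{-1}\varphi_s(x)$. It is not periodic, so these points coincide. Thus all the $\varphi_s$ equal one similarity $\varphi$.

Since $\Phi$ preserves measure, $\nu=J\nu'$, where $J$ is the Jacobian of $\varphi$. The total mass of each of $\nu$ and $\nu'$ is the probability that the root of the layered sample is not isolated. So $J=1$, the map $\varphi$ is an isometry, and $\nu=\nu'$. The non-decreasing functions $s$ and $s'$ then have the same law, and hence agree a.e.

Finally, $\kappa(\|x-y\|,w,w')$ is the connection probability of $(x,s(w))$ and $(y,s(w'))$ in $\cX$, and $\Phi$ preserves it a.e. Therefore $\kappa=\kappa'$ a.e. \qed

\subsection{Proof of Corollary~\ref{cor:dim}}

For a locally compact group $\sG$, let $Y(\sG)\le1$ be the best constant in Young's convolution inequality with exponents $(3/2,3/2)$, normalized as in \cite{Sat}. For unimodular $\sG$, the inequality reads $\|f_1*f_2\|_3\le Y(\sG)\|f_1\|_{3/2}\|f_2\|_{3/2}$. Write $d(\sG)$ for the non-compact dimension. We use the following facts.
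\begin{itemize}
\item $Y(\R)=(3/4)^{1/2}$ \cite{Bec}.
\item $Y(\sG)\le Y(\mathsf N)Y(\sG/\mathsf N)$ for a closed normal subgroup $\mathsf N$ \cite[Proposition 2.2]{CMMP}.
\item $Y(\sG)\le Y(\mathsf H)$ for a closed subgroup $\mathsf H$ \cite{Sat}.
\item $Y(\mathsf L)\le Y(\R)^{d(\mathsf L)}$ for a connected Lie group $\mathsf L$ whose quotient by its radical has finite centre \cite{Sat}.
\end{itemize}
Let $\mathsf L$ be a Lie quotient of the identity component of $\sG$ by a compact normal subgroup. Let $\mathsf R$ be its radical, and let $\mathsf A$ be the quotient of $\mathsf L/\mathsf R$ by its centre. The facts above give
\[
Y(\sG)\le Y(\mathsf R)Y(\mathsf A)\le(3/4)^{(d(\mathsf R)+d(\mathsf A))/2}.
\]
We have $d(\sG)=d(\mathsf R)+d(\mathsf L/\mathsf R)$ \cite{Iwa}. Each non-compact simple factor contributes at least $2$ to $d(\mathsf A)$. Passing to a covering group adds at most $1$ for each such factor, since its maximal compact subgroup has a centre of dimension at most $1$. So $d(\mathsf L/\mathsf R)\le\frac32d(\mathsf A)$, and $Y(\sG)\le(3/4)^{d(\sG)/3}$.

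Now take a SIRG on $\sG$ and three weights $w_1,w_2,w_3$. Put $\kappa_{ab}=\kappa(\cdot,w_a,w_b)$ and $K_{ab}=\int\kappa_{ab}\,dg$. By unimodularity, $K_{ab}=K_{ba}$. Since $\kappa\le1$, Young's inequality and the inequality of arithmetic and geometric means give
\begin{align*}
\iint\kappa_{12}(g)\kappa_{23}(g^{-1}h)\kappa_{13}(h)\,dg\,dh&\le Y(\sG)\,(K_{12}K_{23}K_{13})^{2/3}\\
&\le\tfrac13Y(\sG)\,(K_{12}K_{13}+K_{12}K_{23}+K_{13}K_{23}).
\end{align*}
Integrating over the three weights bounds the triangle density by $Y(\sG)\int D(w)^2P(dw)$. By the last assertion of Theorem~\ref{thm:geometry}(a),
\[
\e[T_{\ge d}]\le(3/4)^{d/3}\sum_i\int D_i(w)^2\,P_i(dw).
\]
The sum is the expected number of ordered pairs of distinct neighbours of the root that lie in the same copy. It is at most $\e[\deg(\deg-1)]$. The final statement follows because $3/\log(4/3)<11$. \qed

\begin{thebibliography}{99}\small
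\bibitem{AL} D.~Aldous and R.~Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.} 12, 2007.
\bibitem{ABS} R.~Aliakbarisani, M.~Bogu\~n\'a and M.~\'A.~Serrano. Clustering does not always imply latent geometry. arXiv:2503.05369.
\bibitem{Alm} P.~Almagro, M.~Bogu\~n\'a and M.~\'A.~Serrano. Detecting the ultra low dimensionality of real networks. \emph{Nat. Commun.} 13, 2022.
\bibitem{BQ} F.~S.~Beckman and D.~A.~Quarles. On isometries of Euclidean spaces. \emph{Proc. Amer. Math. Soc.} 4, 1953.
\bibitem{Bec} W.~Beckner. Inequalities in Fourier analysis. \emph{Ann. of Math.} 102, 1975.
\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm. Group-invariant percolation on graphs. \emph{Geom. Funct. Anal.} 9, 1999.
\bibitem{BS} I.~Benjamini and O.~Schramm. Recurrence of distributional limits of finite planar graphs. \emph{Electron. J. Probab.} 6, 2001.
\bibitem{BJR07} B.~Bollob\'as, S.~Janson and O.~Riordan. The phase transition in inhomogeneous random graphs. \emph{Random Structures Algorithms} 31, 2007.
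\bibitem{BJR11} B.~Bollob\'as, S.~Janson and O.~Riordan. Sparse random graphs with clustering. \emph{Random Structures Algorithms} 38, 2011.
\bibitem{BCCH} C.~Borgs, J.~T.~Chayes, H.~Cohn and N.~Holden. Sparse exchangeable graphs and their limits via graphon processes. \emph{J. Mach. Learn. Res.} 18, 2018.
\bibitem{BCL} C.~Borgs, J.~T.~Chayes and L.~Lov\'asz. Moments of two-variable functions and the uniqueness of graph limits. \emph{Geom. Funct. Anal.} 19, 2010.
\bibitem{BKL} K.~Bringmann, R.~Keusch and J.~Lengler. Geometric inhomogeneous random graphs. \emph{Theoret. Comput. Sci.} 760, 2019.
\bibitem{CMMP} M.~Cowling, A.~Martini, D.~M\"uller and J.~Parcet. The Hausdorff--Young inequality on Lie groups. \emph{Math. Ann.} 375, 2019.
\bibitem{DW} P.~Deprez and M.~V.~W\"uthrich. Scale-free percolation in continuum space. \emph{Commun. Math. Stat.} 7, 2019.
\bibitem{DGM} K.~Dubin, C.~Gorski and M.~Michelen. The geometry of the giant component of random geometric graphs. arXiv:2606.01627.
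\bibitem{Ele} G.~Elek. Finite graphs and amenability. \emph{J. Funct. Anal.} 263, 2012.
\bibitem{Fre} P.~E.~Frenkel. Convergence of graphs with intermediate density. \emph{Trans. Amer. Math. Soc.} 370, 2018.
\bibitem{FGKS} T.~Friedrich, A.~G\"obel, M.~Katzmann and L.~Schiller. Real-world networks are low-dimensional: theoretical and practical assessment. arXiv:2302.06357.
\bibitem{HKP} J.~Hladk\'y, J.~Koml\'os, D.~Piguet, M.~Simonovits, M.~Stein and E.~Szemer\'edi. The approximate Loebl--Koml\'os--S\'os conjecture I: the sparse decomposition. \emph{SIAM J. Discrete Math.} 31, 2017.
\bibitem{HHM} R.~van der Hofstad, P.~van der Hoorn and N.~Maitra. Local limits of spatial inhomogeneous random graphs. \emph{Adv. in Appl. Probab.} 55, 2023. arXiv:2107.08733.
\bibitem{Hru} E.~Hrushovski. Approximate equivalence relations. arXiv:2406.19513.
\bibitem{HJM} H.~Huang, P.~Jiradilok and E.~Mossel. Reconstructing the geometry of random geometric graphs. arXiv:2402.09591.
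\bibitem{Iwa} K.~Iwasawa. On some types of topological groups. \emph{Ann. of Math.} 50, 1949.
\bibitem{Kal} O.~Kallenberg. \emph{Probabilistic Symmetries and Invariance Principles}. Springer, 2005.
\bibitem{Kec} A.~S.~Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.
\bibitem{Kri} D.~Krioukov. Clustering implies geometry in networks. \emph{Phys. Rev. Lett.} 116, 2016.
\bibitem{KPKVB} D.~Krioukov, F.~Papadopoulos, M.~Kitsak, A.~Vahdat and M.~Bogu\~n\'a. Hyperbolic geometry of complex networks. \emph{Phys. Rev. E} 82, 2010.
\bibitem{Kur} V.~Kurauskas. On local weak limit and subgraph counts for sparse random graphs. arXiv:1504.08103.
\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.
\bibitem{LT} J.~Lengler and L.~Todorovi\'c. Existence of small separators depends on geometry for geometric inhomogeneous random graphs. arXiv:1711.03814.
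\bibitem{LS15} L.~Lov\'asz and B.~Szegedy. The automorphism group of a graphon. \emph{J. Algebra} 421, 2015.
\bibitem{NS} I.~Newman and C.~Sohler. Every property of hyperfinite graphs is testable. \emph{SIAM J. Comput.} 42, 2013.
\bibitem{Sat} T.~Satomi. Inequality on the optimal constant of Young's convolution inequality for locally compact groups and their closed subgroups. arXiv:2302.01084.
\bibitem{Sch} O.~Schramm. Hyperfinite graph limits. \emph{Electron. Res. Announc. Math. Sci.} 15, 2008.
\bibitem{Tao} T.~Tao. \emph{Hilbert's Fifth Problem and Related Topics}. American Mathematical Society, 2014.
\bibitem{Ver} A.~M.~Vershik. Random metric spaces and universality. \emph{Russian Math. Surveys} 59, 2004.
\end{thebibliography}

\end{document}
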